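\documentclass[final,3p]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks,colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{eg}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\left[#1\right]}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand*{\dif}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diver}{div}
\allowdisplaybreaks

\begin{document}

\begin{frontmatter}

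\title{Rigidity theorems for ancient Lagrangian mean curvature flows with entropy two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the non-static ancient solutions of the Lagrangian mean curvature flow in $\C^n$ which have bounded Lagrangian angle and whose entropy does not exceed $2$, the entropy of the Lagrangian catenoid. Every connected solution of this kind is the product of a Euclidean space with either the grim reaper or a Joyce--Lee--Tsui translator. The flow is not assumed to be exact or almost calibrated, and the two planes of its blow-down may meet in any dimension or coincide. In $\C^2$ we obtain the complete list of ancient solutions with bounded angle and entropy less than $3$.
\end{abstract}

\begin{keyword}
Lagrangian mean curvature flow \sep ancient solution \sep translator \sep Lagrangian catenoid
\MSC[2020] 53E10 \sep 53C24 \sep 53D12
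\end{keyword}

\end{frontmatter}

\section{Introduction}

Equip $\C^n$ with its complex structure $J$ and the holomorphic volume form $\Omega=\dif z_1\wedge\dots\wedge\dif z_n$. An oriented Lagrangian submanifold $L$ satisfies $\Omega|_L=e^{i\theta}\dif\mathrm{vol}$, where $\theta$ is its Lagrangian angle, and its mean curvature vector is $\bH=J\nabla\theta$. It is special Lagrangian if $\theta$ is constant, almost calibrated if the oscillation of $\theta$ is less than $\pi$, and exact if the Liouville form is exact on $L$.

The basic non-flat example is the Lagrangian catenoid in $\C^2$. Luo and Sun \cite{LS} characterized it among minimal Lagrangian annuli with Legendrian capillary boundary, as conjectured by Li, Wang and Weng \cite{LWW}, and asked for Lagrangian counterparts of other classical uniqueness theorems. Their result has been extended to all dimensions \cite{GLMY}, and the Lagrangian Lawson conjecture and the Fraser--Li conjecture, which they also discuss, are settled in \cite{LMY,PZ}. Without a boundary, the feature that distinguishes the catenoid is that it looks like two planes from far away. The same is true of its higher dimensional versions, the Lawlor necks \cite{Law}, whose uniqueness is studied in \cite{IJO,LLS,LW}. These necks are expected to model singularities of the Lagrangian mean curvature flow \cite{Joy}. A singularity model need not be minimal, however. In general it is only an ancient solution.

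Let us fix the terminology. An \emph{ancient solution} is a smooth family of proper Lagrangian immersions $F_t:M^n\to\C^n$, $t\le0$, of a connected oriented manifold, with $\partial_tF=\bH$. We denote the time slices by $L_t$. The solution has \emph{bounded angle} if $\theta$ can be chosen as a smooth bounded real function on $M\times(-\infty,0]$. Its \emph{entropy} is
\[
\mathcal E=\sup_{t\le0,\ z_0\in\C^n,\ \tau>0}(4\pi\tau)^{-n/2}\int_{L_t}e^{-\abs{z-z_0}^2/4\tau}.
\]
A \emph{blow-down} is a limit of the flows $R_i^{-1}L_{R_i^2t}$ with $R_i\to\infty$. The catenoid has entropy $2$. So do the grim reaper and the translators of Joyce, Lee and Tsui \cite{JLT} (see Example \ref{exam}), and no non-static solution with bounded angle has smaller entropy. This leads to the following problem.

\begin{quest}\label{quest}
Which non-static ancient solutions with bounded angle have entropy $2$?
\end{quest}

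The main earlier result is the following theorem from \cite{LSS}.

\begin{theorem}[Lotay, Schulze and Sz\'ekelyhidi]\label{LSS}
Consider an exact ancient solution with bounded angle and finite entropy, which is almost calibrated if $n\ge3$. If one of its blow-downs consists of two planes which have distinct angles and meet along a line, then the solution is a translator.
\end{theorem}

They ask whether translators other than those of Joyce, Lee and Tsui occur. Translators whose blow-down consists of two planes meeting along a line are classified in the recent preprint \cite{Tr}. Transverse planes were treated, for exact almost calibrated flows, by Lambert, Lotay and Schulze \cite{LLS}.

In this paper we answer Question \ref{quest} completely. We first show that such a flow is a translator, without any of the additional hypotheses of Theorem \ref{LSS} (Theorem \ref{mainthm:1}). Then we identify it (Theorem \ref{mainthm:2}):
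\begin{quote}
\emph{An ancient solution in $\C^n$ with bounded angle and entropy at most $2$ is either a static special Lagrangian, or the product of a Euclidean space with the grim reaper or with a Joyce--Lee--Tsui translator.}
\end{quote}
For $n=2$ the bound $\mathcal E<3$ suffices, and the static solutions can be listed too (Corollary \ref{cor}). For $n\ge3$ we make no claim about the static ones. This may be viewed as a Lagrangian counterpart of the classification of ancient low entropy flows in $\R^3$ by Choi, Haslhofer and Hershkovits \cite{CHH}. It applies to each component of any smooth blow-up limit of a compact zero-Maslov flow at a singular point of density at most $2$.

Since the work of Neves \cite{Nev}, sheets with different angles have been separated by means of a primitive of the Liouville form, which is why exactness or rationality is usually assumed. Our main observation is that no primitive is needed (Lemmas \ref{lem:step} and \ref{lem:sheets}). If two such sheets are joined by small necks, then the flux of $\theta$ through the necks is the rate at which one sheet loses mass. When this mass is measured with a holomorphic Gaussian weight, it is quantized up to an error much smaller than the flux. So the flux decays from each scale to the next, and there are no necks. A second new ingredient is an explicit subsolution (Lemma \ref{lem:sub}), which reduces the uniqueness of the Joyce--Lee--Tsui translators to the maximum principle. This last step overlaps with \cite{Tr}. We do not use that paper and claim no priority for the case it treats.

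Three ideas are borrowed. The use of the growth of caloric functions to force the two sheets to meet comes from \cite{LSS}, following Colding and Minicozzi \cite{CM}. The improvement of flatness by a weighted monotonicity formula is in the spirit of \cite{DGS}. The quaternionic forms in Lemma \ref{lem:angle} are a weighted version of the calibrations of Nance \cite{Nan}.

The paper is organized as follows. Section 2 concerns the blow-down and contains the separation of the two sheets. The classification is stated and proved in Section 3.

\section{Properties of the blow-down and the Lagrangian angle}

Consider an ancient solution with bounded angle and finite entropy, and write $\Box=\partial_t-\Delta$. Then $\Box\theta=0$, and $\Box\ell=0$ for every linear function $\ell$. For $X=(z_0,t_0)$ and $t=t_0-\tau<t_0$, put
\[
\Phi_X=(4\pi\tau)^{-n/2}e^{-\abs{z-z_0}^2/4\tau},\qquad S_X=\bH+\frac{(z-z_0)^\perp}{2\tau},\qquad \av f_{X,\tau}=\int_{L_{t_0-\tau}}f\Phi_X,
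\]
and set $\Phi_X=0$ for $t\ge t_0$. For $f$ compactly supported in space, Huisken's formula \cite{Hui} reads
\begin{equation}\label{eq:huisken}
\frac{\dif}{\dif\tau}\av f_{X,\tau}=\av{f\abs{S_X}^2-\Box f}_{X,\tau}.
\end{equation}
If $f,g\ge0$ have polynomial growth and $\Box f\le g$, the usual cutoff argument gives
\begin{equation}\label{eq:mono}
\av f_{X,\tau_1}+\int_{\tau_1}^{\tau_2}\av{f\abs{S_X}^2}_{X,\tau}\dif\tau\le\av f_{X,\tau_2}+\int_{\tau_1}^{\tau_2}\av g_{X,\tau}\dif\tau .
\end{equation}
Differentiating $\int\varphi^2f$, where $f\ge0$ and $\varphi$ is a spacetime cutoff, we also get
\begin{equation}\label{eq:energy}
\iint\varphi^2\Big(\tfrac12f\abs{\bH}^2-\Box f\Big)\le C(\varphi)\iint_{\operatorname{supp}\varphi}f .
\end{equation}
In particular, $\iint\abs{\nabla\theta}^2$ is uniformly bounded on unit parabolic cylinders, for all rescalings of the flow.

We use the following structure theorem, due to Neves \cite{Nev} and proved for ancient solutions in \cite[Theorem 3.1 and Lemma 3.2]{LLS}. (For $n=1$, apply it to the product with a line.) Let $R_i\to\infty$ and $L^i_t=R_i^{-1}L_{R_i^2t}$. After passing to a subsequence, there are special Lagrangian integral cones $C_1,\dots,C_N$ with distinct angles $\theta_1<\dots<\theta_N$ such that
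\begin{equation}\label{eq:neves}
\int_{L^i_t}f(\theta)\varphi\to\sum_jf(\theta_j)\int_{C_j}\varphi\quad\text{for all }t<0,\qquad \iint_K\abs{\nabla\theta}^2\to0 .
\end{equation}
Here $f\in C^2(\R)$, $\varphi\in C_c^\infty(\C^n)$, and $K$ is any compact subset of $\C^n\times(-\infty,0)$.

Let $\Theta_n$ be the infimum of the densities of special Lagrangian integral cones in $\C^n$ other than planes of multiplicity one. Then $1<\Theta_n\le2$ by Allard's theorem. Also $\Theta_2=2$, because in $\C^2$ such cones are sums of planes. \emph{In the rest of this section we assume that $\theta$ is not constant and that $\mathcal E<1+\Theta_n$.}

\begin{lem}\label{lem:basic}
Every blow-down consists of two planes $P_1,P_2$ of multiplicity one, possibly equal as sets, with angles $\theta_1=\inf\theta$ and $\theta_2=\sup\theta$. Moreover $\theta_1<\theta<\theta_2$, $\mathcal E=2$, and every $L_t$ is embedded. For every $X$ and almost every $\tau$,
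\begin{equation}\label{eq:HS}
\tau\av{\abs{\nabla\theta}^2}_{X,\tau}\le C\big(E+\sqrt E\big),\qquad\text{where }E=\tau\av{\abs{S_X}^2}_{X,\tau}.
\end{equation}
\end{lem}
\begin{proof}
Apply \eqref{eq:mono} to $(\theta-\theta_N)_+^3$ and $(\theta_1-\theta)_+^3$ and let $\tau_2\to\infty$. This gives $\theta_1\le\theta\le\theta_N$, so $N\ge2$. The densities of the cones add up to $\lim_{\tau\to\infty}\av1_{X,\tau}=\mathcal E$. Hence $N=2$, both cones are planes of multiplicity one, and $\mathcal E=2$. The strict inequalities follow from the strong maximum principle.

Take $z_0=0$. We have $\diver(Jz)^\top=\langle z,\nabla\theta\rangle$ and $(Jz)^\top=2\tau(JS_X+\nabla\theta)$. Therefore
\[
\diver\big(\theta\Phi_X(Jz)^\top\big)=\big(2\tau\abs{\nabla\theta}^2+\langle2\tau\nabla\theta-\theta z,JS_X\rangle\big)\Phi_X .
\]
Integration and the Cauchy--Schwarz inequality give \eqref{eq:HS}. If $X$ were a double point, then $\av1_{X,\tau}=2$ for all $\tau$, so $S_X=0$. By \eqref{eq:HS}, $\theta$ would be constant on all earlier time slices, which is impossible.
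\end{proof}

Set $\vartheta=\theta_2-\theta_1$. For the next two lemmas we rotate $\C^n$ so that $\theta_1=0$, and put
\[
b=\tfrac18\min\{\vartheta,\pi\},\qquad A=2n+7,\qquad Q_r=B_r\times(-r^2,r^2).
\]
Fix a smooth function $\chi\ge0$ supported in $(5b/2,7b/2)$ with $\chi(3b)>0$. Define $f_0$ by $f_0''=-\chi$ and $f_0(0)=f_0(\vartheta)=0$. Then $f_0>0$ on $(0,\vartheta)$, and $\Box f_0(\theta)=\chi(\theta)\abs{\nabla\theta}^2$.

Consider a translated and rescaled copy of the flow which is defined for $t\le1$ and passes through the spacetime origin with $\theta=3b$ there. We call it \emph{$(\eps,d)$-flat} with respect to a real $n$-dimensional subspace $\Pi$ if
\begin{enumerate}
\item[(i)] every point of the flow in $Q_1$ with $\theta\le6b$ is within distance $\eps$ of $\Pi$;
\item[(ii)] $\iint_{Q_1}\chi(\theta)\abs{\nabla\theta}^2\le\eps^A$;
\item[(iii)] $\av{f_0(\theta)}_{X,\eps^2}\le d$ for all $X\in Q_1$.
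\end{enumerate}

\begin{lem}\label{lem:step}
There are positive constants $\rho<1/10$, $\delta<f_0(3b)$, $\eps_0$ and $C_0$, depending only on $n$ and $\vartheta$, with the following property. Suppose that the flow is $(\eps,d)$-flat with respect to $\Pi$, where $\eps\le\eps_0$, $d\le\delta$, and $\Pi$ is within $\delta$ of a Lagrangian plane of angle $0$. Then its parabolic dilation by $\rho^{-1}$ is $(\eps/2,d+\eps)$-flat with respect to a subspace $\Pi'$ with $\dist(\Pi,\Pi')\le C_0\eps$.
\end{lem}
\begin{proof}
We choose $\rho$, an auxiliary constant $\eta<\min\{b/2,\vartheta/16\}$, then $\delta$, and then $\eps_0$ sufficiently small, in this order. Constants $C,c$ may depend on $\eta$ and $\delta$, while $C_0$ does not. Let $I=[\eta,\vartheta-\eta]$, and write $1_I$ for $1_I(\theta)$.

\emph{Step 1: the neck region is small.} Choose $\delta$ so that $f_0\ge4\delta$ on $I'=[\eta/2,\vartheta-\eta/2]$. Let $p\in Q_{9/10}$ be a point of the flow with $\theta(p)\in I'$. By \eqref{eq:mono} and (iii),
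\[
\int_0^{\eps^2}\av{\chi\abs{\nabla\theta}^2}_{p,\tau}\dif\tau\ge3\delta .
\]
The complement of $Q_1$ contributes at most $Ce^{-c/\eps^2}<\delta$ to this integral. Now integrate over all such $p$, and use Fubini's theorem, the entropy bound and (ii). We find that $\{\theta\in I'\}\cap Q_{9/10}$ has spacetime measure at most $C\eps^{A+2}$.

Next apply \eqref{eq:energy} to $f(\theta)$, where $f\ge0$ is supported in $I'$ and $f''\ge1_I-C\chi$. Together with the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:small}
\iint_{Q_{4/5}}1_I\le C\eps^{A+2},\qquad\iint_{Q_{4/5}}1_I\abs{\nabla\theta}^2\le C\eps^{A},\qquad\iint_{Q_{4/5}}1_I\abs{\nabla\theta}\le C\eps^{A+1}.
\end{equation}

\emph{Step 2: improvement of (i).} Let $\ell$ be a linear function of norm one vanishing on $\Pi$. Let $g=g(\theta)$ be a cutoff which equals $1$ for $\theta\le b$ and $0$ for $\theta\ge2b$. Let $\varphi$ be a spacetime cutoff which equals $1$ on $Q_{1/2}$ and is supported in $Q_{4/5}$. Then $\abs{g\ell}\le\eps$ in $Q_1$, and $\abs{\Box(g\ell)}\le C1_I(1+\abs{\nabla\theta}^2)$.

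Let $q\in Q_{1/4}$ be a point of the flow with $\theta(q)<\eta$. Formula \eqref{eq:huisken} for $\varphi g\ell$ and an integration by parts give
\begin{gather*}
\ell(q)=m(q)-\iint\varphi g\ell\abs{S_q}^2\Phi_q+\iint\varphi\,\Box(g\ell)\,\Phi_q,\\
m(q)=\iint g\ell\,\Big(\Phi_q(\partial_t+\Delta)\varphi+2\langle\nabla\varphi,\nabla\Phi_q\rangle\Big).
\end{gather*}
The integrand of $m$ vanishes in $Q_{1/2}$, and $\abs{(\partial_t+\Delta)\varphi}\le C_0(1+\abs\bH)$. So $m$ is a smooth function on the whole cylinder $Q_{1/4}$, and $\norm m_{C^2}\le C_0\eps$.

The function $\vartheta-\theta$ is positive and caloric, and $\av{\vartheta-\theta}_{q,\tau}\to\vartheta$ as $\tau\to\infty$. Hence \eqref{eq:mono} gives $\iint(\vartheta-\theta)\abs{S_q}^2\Phi_q\le\theta(q)<\eta$. It follows that
\begin{equation}\label{eq:good}
\abs{\ell(q)-m(q)}\le C_0\eta\eps+CU(q),\qquad U(q)=\iint_{Q_{4/5}}1_I(1+\abs{\nabla\theta}^2)\Phi_q .
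\end{equation}
By \eqref{eq:small} and Fubini's theorem, the points of the flow in $Q_{1/4}$ with $U>\eps^2$ form a set of measure at most $C\eps^{A-2}$.

Now let $p\in Q_{1/5}$ be any point of the flow with $\theta(p)\le6b$. Then $\av{\vartheta-\theta}_{p,\tau}\ge\vartheta/4$ for all $\tau$. The region $\{\theta\ge\vartheta-\eta\}$ contributes at most $2\eta\le\vartheta/8$ to this. Taking $\tau\in[\eps^4,2\eps^4]$, we see that the points with $\theta<\vartheta-\eta$ within parabolic distance $C\eps^2$ of $p$ have measure at least $c\eps^{2n+4}$. Since $A-2>2n+4$, one of these points $q$ satisfies $\theta(q)<\eta$ and $U(q)\le\eps^2$. By \eqref{eq:good},
\[
\abs{\ell(p)-m(p)}\le C_0\eta\eps+C\eps^2 .
\]
This applies in particular to $p=0$, where $\ell=0$. For $p=(z,t)\in Q_\rho$, Taylor's formula then yields
\[
\abs{\ell(z)-D_zm(0)z}\le C_0(\rho^2+\eta)\eps+C\eps^2 .
\]
Let $\ell$ run through an orthonormal basis of the annihilator of $\Pi$, and let $\Pi'$ be the common kernel of the functions $\ell-D_zm(0)$. Then $\dist(\Pi,\Pi')\le C_0\eps$. By the choice of the constants, $\dist(z,\Pi')\le\rho\eps/2$ for all such $p$.

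\emph{Step 3: improvement of (ii).} Choose complex linear coordinates $\tilde z$, close to special unitary ones, in which $\Pi=\R^n$. Put
\[
\Lambda=16A\abs{\log\eps},\qquad\psi=\exp\Big(-\Lambda\sum_k\tilde z_k^2\Big),\qquad\tilde\theta=\theta-\Lambda\Ima\sum_k\tilde z_k^2 .
\]
The form $\psi\Omega$ is closed and restricts to $e^{i\tilde\theta}\abs\psi\dif\mathrm{vol}$. In this step we work in $\{\theta<6b\}\cap Q_1$. By (i), in this set we have
\[
\abs{\tilde\theta-\theta}\le C\Lambda\eps<b/4,\qquad\abs{\nabla(\tilde\theta-\theta)}\le C\Lambda,\qquad\abs\psi\le2 .
\]
Moreover $\abs\psi\le C\eps^{2A}$ outside $B_{1/2}$, and $\abs\psi\ge\eps^{1/4}$ in $B_\rho$ if $\rho$ is small.

Let $\varphi$ now be a spatial cutoff which equals $1$ on $B_{1/2}$ and is supported in $B_{3/5}$. For $a\in(3b/2,5b)$ set
\[
D_a=\{\theta<6b,\ \tilde\theta<a\},\qquad \Xi_a=-\Ima(e^{-ia}\psi\Omega).
\]
The boundary of $D_a$ is the level set $\{\tilde\theta=a\}$. Along it, $\Xi_a$ vanishes on $TL_t$. Since $\iota_{\bH}\Omega=i\,\iota_{\nabla\theta}\Omega$, we also have $\iota_{\bH}\Xi_a=-\abs\psi\,\iota_{\nabla\theta}\dif\mathrm{vol}$ there.

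Fix a smooth function $\tilde\chi\ge0$ which is supported in $(3b/2,5b)$ and equals $1$ on $[2b,4b]$. Define
\[
V(t)=\int\tilde\chi(a)\int_{D_a(t)}\varphi\,\Xi_a\dif a .
\]
For almost every $a$, apply Stokes' theorem to $\varphi\Xi_a$ on the spacetime track of $D_a$. Then integrate in $a$ by the coarea formula. For $-1/2<t_1<t_2<1/2$ we obtain
\begin{equation}\label{eq:flux}
\mathcal F:=\int_{t_1}^{t_2}\!\!\int\varphi\,\tilde\chi(\tilde\theta)\abs\psi\langle\nabla\theta,\nabla\tilde\theta\rangle=V(t_1)-V(t_2)+O(\eps^{2A}).
\end{equation}
The error comes from $\iota_\bH(\dif\varphi\wedge\Xi_a)$. By \eqref{eq:small}, $\abs{\mathcal F}\le C\eps^A$.

By \eqref{eq:small} we can choose $t_1\in(-1/2,-1/4)$ and $t_2\in(1/4,1/2)$ at which
\[
\int_{L_t\cap B_{4/5}}1_I(1+\abs{\nabla\theta})\le C\eps^{A+1}.
\]
Fix either of these two times. By the coarea formula there is a regular value $a_0\in(b/2,b)$ such that the boundary of $D=\{\theta<a_0\}$ has measure at most $C\eps^{A+1}$ in $B_{4/5}$. For every $a$ as above, $D\subset D_a$ and $D_a\setminus D\subset\{\theta\in I\}$.

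Project the oriented manifold $D\cap B_{4/5}$ orthogonally to $\Pi$. Its multiplicity on $\Pi\cap B_{7/10}$ is an integer valued function $u$ of total variation at most $C\eps^{A+1}$. By the Poincar\'e inequality, $u$ is within $C\eps^{A+1}$ of an integer $k(t)$ in $L^1$. Since $\psi\Omega$ is closed, the homotopy formula for the projection gives
\[
\int_D\varphi\psi\Omega=\int_\Pi u\,\varphi\psi\Omega+O(\eps^{A+1})=k(t)\int_\Pi\varphi\psi\Omega+O(\eps^{A+1}).
\]
Consequently
\[
V(t_j)=k(t_j)V_0+O(\eps^{A+1}),\qquad V_0=\int\tilde\chi(a)\int_\Pi\varphi\,\Xi_a\dif a .
\]
The function $\psi$ is positive on $\Pi$, the phase of $\Omega|_\Pi$ is close to $0$, and $0<3b/2<a<5\pi/8$. Hence $V_0\ge c\Lambda^{-n/2}$, which is much larger than $\eps^A$. Thus \eqref{eq:flux} forces $k(t_1)=k(t_2)$, and therefore $\abs{\mathcal F}\le C\eps^{A+1}$.

Finally, $\langle\nabla\theta,\nabla\tilde\theta\rangle\ge\abs{\nabla\theta}^2-C\Lambda\abs{\nabla\theta}$ and $\chi(\theta)\le C\tilde\chi(\tilde\theta)$. Using \eqref{eq:small} once more, we get
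\[
\iint_{Q_\rho}\chi(\theta)\abs{\nabla\theta}^2\le C\Lambda\,\eps^{A+3/4}\le\rho^n(\eps/2)^A .
\]
This is (ii) for the dilated flow.

\emph{Step 4: propagation of (iii).} For $X\in Q_\rho$, \eqref{eq:mono} and (ii) give
\[
\av{f_0(\theta)}_{X,(\rho\eps/2)^2}\le d+C(\rho\eps)^{-n}\eps^A+Ce^{-c/\eps^2}\le d+\eps .\qedhere
\]
\end{proof}

Iterating this lemma separates the two sheets.

\begin{lem}\label{lem:sheets}
Suppose that $L^i_t$ converges to the blow-down $P_1\cup P_2$. On every compact subset of $\C^n\times(-\infty,0)$, for large $i$ the flow $L^i_t$ is the union of two disjoint smooth sheets. The $j$-th sheet converges smoothly to $P_j$ with multiplicity one, and $\theta\to\theta_j$ on it.
\end{lem}
\begin{proof}
Suppose that $\theta=3b$ at points $X_i$ of $L^i$ which converge to a point with $t<0$. Translate $X_i$ to the origin, and dilate by a fixed factor so that $Q_2$ corresponds to negative times. Fix $\eps\le\eps_0$ with $2(1+C_0)\eps\le\delta/2$. We claim that for large $i$ the flow is $(\eps,\delta/2)$-flat with respect to $P_1$.

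A point $p$ with $\theta(p)\le6b$ satisfies $\av{\vartheta-\theta}_{p,\tau}\ge\vartheta/4$ for all $\tau$. By \eqref{eq:neves}, such points, which include $X_i$, can accumulate only on $P_1$. This gives (i). Property (ii) follows from \eqref{eq:neves}. Since $f_0(0)=f_0(\vartheta)=0$, property (iii) follows from \eqref{eq:neves} and \eqref{eq:mono}, by comparison with a fixed earlier time slice.

Fix such an $i$. By the choice of $\eps$, Lemma \ref{lem:step} can be applied indefinitely. We obtain $\av{f_0(\theta)}_{X_i,\tau_k}\le\delta$ for a sequence $\tau_k\to0$. Hence $f_0(3b)\le\delta$, a contradiction.

Thus, on compact sets and for large $i$, the sets $\{\theta<3b\}$ and $\{\theta>3b\}$ are separate smooth proper flows. By \eqref{eq:neves} they converge to $P_1$ and $P_2$ with multiplicity one. White's local regularity theorem \cite{Whi} shows that the convergence is smooth.
\end{proof}

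Let $\mathcal H$ be the space of functions on $M\times(-\infty,0]$ spanned by $1$, $\theta$ and the real linear functions. Put $\norm u_R^2=\av{u^2}_{0,R^2}$. This is nondecreasing in $R$, and it defines a norm on $\mathcal H$ for large $R$. In the next lemma, and in the proof of Theorem \ref{mainthm:1}, all scales $R$ are powers of $2$.

\begin{lem}\label{lem:growth}
Let $W$ be a space of linear functions, no nonzero element of which restricts to a function of the form $a+a'\theta$.
\begin{enumerate}
\item[(a)] Let $R_i\to\infty$ and $\ell_i\in W$ with $\norm{\ell_i}_{R_i}=1$. Along a subsequence, the functions $\ell_i(R_i\,\cdot)$ converge smoothly on the two sheets of $L^i$ to a pair of linear functions on $P_1$ and $P_2$, and the norms converge. Moreover, $\norm\ell_R=R^{1+o(1)}$ for every $\ell\in W\setminus\{0\}$.
\item[(b)] For all large $R$ there are points $p_1,p_2$ on the two different sheets of $L_{-R^2}\cap B_R$ such that $\ell(p_1)=\ell(p_2)$ for all $\ell\in W$.
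\end{enumerate}
\end{lem}
\begin{proof}
Let $u_i\in\mathcal H$ with $\norm{u_i}_{\sigma R_i}\le1$. Apply \eqref{eq:mono} to $\abs{u_i}$, and then the Cauchy--Schwarz inequality. The rescaled functions satisfy
\[
u_i^2\le C(\sigma,t)\exp\Big(\frac{\abs z^2}{2(\sigma^2+\abs t)}\Big),\qquad-\sigma^2<t<0 .
\]
By Lemma \ref{lem:sheets}, a subsequence converges smoothly to a pair $\bar u$ of solutions of the heat equation on $P_1$ and $P_2$. Since $2(\sigma^2+\abs t)>4\abs t$, we also have $\norm{u_i}_{rR_i}\to\norm{\bar u}_r$ for $r<\sigma$. Expansion in caloric Hermite polynomials gives $\norm{\bar u}_r^2=\sum_{k\ge0}c_kr^{2k}$, where $c_k\ge0$ is the contribution of degree $k$.

For $d\in\{3/4,3/2\}$ we deduce the following three annulus property. There is $R_0$ such that, for $R\ge R_0$ and $u\in\mathcal H$,
\begin{equation}\label{eq:three}
\norm u_{2R}>2^d\norm u_R\quad\Longrightarrow\quad\norm u_{4R}>2^d\norm u_{2R}.
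\end{equation}
Indeed, counterexamples normalized by $\norm{u_i}_{2R_i}=1$ would have a limit with $\sum c_k4^k=1$ and $\sum c_k4^k(4^{k-d}+4^{d-k})\le2$. This is impossible because $d$ is not an integer.

Elements of $\mathcal H$ grow at most linearly. So \eqref{eq:three} with $d=3/2$ gives $\norm u_{2R}\le2^{3/2}\norm u_R$ for all $u\in\mathcal H$ and $R\ge R_0$. Hence every normalized limit is defined for all $t<0$ and is affine on each plane, and the norms converge at all scales.

Let $\mathcal H_0$ be the set of $u$ with $\norm u_{2R}\le2^{3/4}\norm u_R$ for all $R\ge R_0$. The normalized limits of such a function are constant on each plane, so $\norm u_R=R^{o(1)}$. Conversely, $\norm u_R=o(R^{3/4})$ implies $u\in\mathcal H_0$ by \eqref{eq:three}. Thus $\mathcal H_0$ is a vector space. An orthonormal family in it converges to an orthonormal family of pairs of constants. So $\dim\mathcal H_0\le2$, and $\mathcal H_0$ is spanned by $1$ and $\theta$.

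By \eqref{eq:three} and the compactness of the unit sphere of $W$, there is therefore $R_1$ such that $\norm\ell_{2R}\ge2^{3/4}\norm\ell_R$ for all $\ell\in W$ and $R\ge R_1$. A normalized limit satisfies this inequality at arbitrarily small scales, so it has no constant term. In particular $\norm\ell_{2R}/\norm\ell_R\to2$. This proves (a).

For (b), let $R_i\to\infty$, and take bases $(\ell_{i,k})_k$ of $W$ which are orthonormal for $\norm\cdot_{R_i}$. Their limits are linearly independent pairs of linear functions. Consider the maps
\[
(p_1,p_2)\mapsto\big(\ell_{i,k}(R_ip_1)-\ell_{i,k}(R_ip_2)\big)_k
\]
on the product of the two sheets of $L^i_{-1}$. They subconverge smoothly to a surjective linear map on $P_1\times P_2$. By the inverse function theorem they have zeros tending to the origin.
\end{proof}

\section{Main results and proofs}

Write $z=(w,x+iy)\in\C^m\times\C$, where $m=n-1$, and let $T=\partial_x$. We say that a flow \emph{splits} if it is the product of a line with an ancient solution in $\C^{n-1}$. We have

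\begin{theorem}\label{mainthm:1}
Consider an ancient solution with bounded non-constant angle and $\mathcal E<1+\Theta_n$, which does not split. After a unitary transformation and a parabolic dilation, $\theta+y$ is constant and $L_t=L_0+tT$. Moreover, the blow-down $P_1\cup P_2$ is unique, and $P_1\cap P_2=\R T$.
\end{theorem}
\begin{proof}
Consider the linear functions $\ell$ which restrict to a function $a+a'\theta$ on the flow. If $a'=0$ for some $\ell\ne0$, then the constant vector $JD\ell$ is everywhere tangent and the flow splits. So these functions form a space of dimension at most one. If the dimension were zero, Lemma \ref{lem:growth}(b), with $W$ the space of all linear functions, would give a double point. This contradicts Lemma \ref{lem:basic}.

We may therefore normalize so that $\theta+y$ is constant. Then $\bH=-J(JT)^\top=T^\perp$, which means that $L_t=L_0+tT$.

Let $W$ be spanned by $x$ and the real and imaginary parts of the $w_k$. The points $p_1,p_2$ of Lemma \ref{lem:growth}(b) can differ only in the coordinate $y$, so $\abs{p_1-p_2}\le\vartheta$. Put $X=(p_1,-R^2)$. On $B_{2R}\times[-2R^2,-R^2]$ both sheets have curvature at most $C/R$. So at time $-R^2-R$ each of them passes within a bounded distance of $p_1$. Writing them as graphs over their tangent planes, we get $\av1_{X,R}\ge2-C/R$. Hence, by \eqref{eq:mono} and \eqref{eq:HS},
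\[
\int_R^\infty\av{\abs{S_X}^2}_{X,\tau}\dif\tau\le CR^{-1},\qquad\int_{R^2}^{20R^2}\av{\abs{\nabla\theta}^2}_{X,\tau}\dif\tau\le CR^{-1/2}.
\]
The rescaled sheets are bounded in every $C^k$ norm. By interpolation there is $c>0$ such that, for all very negative $t$,
\[
\abs t^{1/2}\abs{\nabla\theta}+\abs t\abs{\nabla^2\theta}\le C\abs t^{-c}\quad\text{on }L_t\cap B_{\sqrt{\abs t}} .
\]

At a very negative time $t_1$, choose a point of $M$ on the $j$-th sheet in $B_{\sqrt{\abs{t_1}}/2}$, and follow it backwards in time. It moves with speed $\abs{\nabla\theta}$, so it stays in $B_{\sqrt{\abs t}}$. Its tangent plane turns with speed at most $C\abs{\nabla^2\theta}\le C\abs t^{-1-c}$. So this plane converges at the rate $\abs t^{-c}$, and its limit is the plane $P_j$ of every blow-down.

Suppose that $\ell\in W\setminus\{0\}$ vanishes on $P_1+P_2$. Then $\abs{\nabla\ell}\le CR^{-2c}$ at these two points at time $-R^2$. Since $\norm\ell_R=R^{1+o(1)}$, the normalized limits of $\ell$ are linear functions with zero gradient. This contradicts Lemma \ref{lem:growth}(a). On the other hand $y$ is bounded on the flow, so it vanishes on $P_1+P_2$. Thus $P_1+P_2=\{y=0\}$, and $P_1\cap P_2=J(P_1+P_2)^\perp=\R T$.
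\end{proof}

To identify the translator we need the examples of Joyce, Lee and Tsui, parametrized by their Lagrangian angle.

\begin{eg}[Joyce--Lee--Tsui translators]\label{exam}
Let $m\ge1$ and $a_1,\dots,a_m>0$. For $\sigma\in\R$ put
\[
r_k^2=\frac1{a_k}+\sigma^2,\qquad P=\frac1{\sigma^2}\Big(e^{\sigma^2}\prod_k(1+a_k\sigma^2)-1\Big),\qquad\omega_k(\sigma)=\int_0^\sigma\frac{\dif\sigma}{r_k^2\sqrt P},
\]
and
\[
\theta(\sigma)=\sum_k\omega_k+\arg(\sigma+iP^{-1/2}).
\]
By \cite[Corollary I]{JLT}, the set
\begin{equation}\label{eq:JLT}
\Big\{\Big(\xi_1r_1e^{i\omega_1},\dots,\xi_mr_me^{i\omega_m},\ \tfrac12\sigma^2-\tfrac12\abs\xi^2-i\theta(\sigma)\Big):\ \xi\in\R^m,\ \sigma\in\R\Big\}
\end{equation}
is an embedded Lagrangian translator with velocity $T$, diffeomorphic to $\R^n$. By the same corollary, the limits $\bar\omega_k=\omega_k(+\infty)$ define a diffeomorphism $a\mapsto\bar\omega$ from $(0,\infty)^m$ onto $\{\bar\omega_k>0,\ \sum\bar\omega_k<\pi/2\}$.

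A direct computation gives $\dif\theta/\dif\sigma=-P^{-1/2}$. So $\theta$ can be used as a parameter. It ranges over $(\theta_1,\theta_2)$, where $\theta_1=\sum\bar\omega_k$ and $\theta_2=\pi-\sum\bar\omega_k$. Set $\gamma_k(\theta)=r_ke^{i\omega_k}$ and $\zeta=-\sigma\sqrt P-i$, and let primes denote derivatives in $\theta$. Then
\begin{equation}\label{eq:ode}
\bar\gamma_k\gamma_k'=\zeta,\qquad\zeta\prod_k\gamma_k\in\R e^{i\theta},\qquad\gamma_k''=\frac{\abs\zeta^2}{r_k^2}\Big(1+\sum_{l\ne k}r_l^{-2}\Big)\gamma_k .
\end{equation}
The last identity follows from $(r_k^2)'=2\Rea\zeta$ and $\zeta'=\abs\zeta^2(1+\sum_lr_l^{-2})$. Since $\abs{\omega_k'}=r_k^{-2}\le a_k$ and $P\ge e^{\sigma^2/2}$, we also have
\begin{equation}\label{eq:tails}
\abs{\omega_k-\bar\omega_k}\le a_k(\theta-\theta_1),\qquad\abs{\omega_k+\bar\omega_k}\le a_k(\theta_2-\theta),\qquad\min_j\abs{\theta-\theta_j}\le Ce^{-\sigma^2/4}.
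\end{equation}
\end{eg}

In the next three lemmas, $L\subset\C^n$ with $n\ge2$ is a Lagrangian translator on which $\theta+y$ is constant. The operator $\cL=\Delta+\langle\nabla x,\nabla\cdot\rangle$ satisfies $\cL z=T$ and $\cL\theta=0$.

\begin{lem}\label{lem:sub}
Let $\gamma_1,\dots,\gamma_m$ be as in Example \ref{exam}, and defined on the range of the angle $\theta$ of $L$. Put $G_k=\Ima\big(w_k\bar\gamma_k(\theta)\big)$. Then $\cL\abs G^2\ge0$.
\end{lem}
\begin{proof}
We have
\[
\cL G_k=\abs{\nabla\theta}^2\Ima(w_k\bar\gamma_k'')+2\Ima\big(\langle\nabla w_k,\nabla\theta\rangle\bar\gamma_k'\big).
\]
So the claim is clear where $\nabla\theta=0$ or $G=0$. At any other point, take an orthonormal frame $e_1,\dots,e_n$ with $e_1=\nabla\theta/\abs{\nabla\theta}$. Let $U$ be the unitary matrix with entries
\[
U_{ki}=r_k^{-1}\bar\gamma_k\dif w_k(e_i)\quad(k\le m),\qquad U_{ni}=\dif z_n(e_i).
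\]
By \eqref{eq:ode}, $\det U=\pm\zeta/\abs\zeta$. For $i\ge2$ we have $\Ima U_{ni}=0$ and $\Ima U_{ki}=r_k^{-1}e_i(G_k)$.

Put $\mathsf D=\diag(r_k^{-1})$ and $v=\mathsf DG$, and let $\mathsf P$ be the orthogonal projection of $\R^m$ onto $v^\perp$. Matrix norms without a subscript are Hilbert--Schmidt norms. Then $\norm{\mathsf{PD}}^2=\sum r_k^{-2}-\abs{\mathsf Dv}^2/\abs v^2$, so \eqref{eq:ode} gives
\begin{equation}\label{eq:LG}
\tfrac12\cL\abs G^2=\abs{\nabla G}^2+\abs{\nabla\theta}^2\abs\zeta^2\abs v^2\big(1+\norm{\mathsf{PD}}^2\big)+2\abs{\nabla\theta}\Ima\Big(\bar\zeta\sum_kv_kU_{k1}\Big).
\end{equation}
Apply a real orthogonal matrix to the first $m$ rows of $U$, so that the first row becomes $\sum_kv_kU_{ki}/\abs v$. Let $U'$ be the matrix obtained by deleting the first row and the first column. The cofactor identity for unitary matrices gives
\[
\sum_kv_kU_{k1}=\pm\abs v\,\frac\zeta{\abs\zeta}\,\overline{\det U'} .
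\]
For $0\le t\le1$, the matrix $\Rea U'+it\Ima U'$ is a convex combination of $U'$ and $\overline{U'}$. So it and its adjugate have operator norm at most one. Differentiating its determinant in $t$ gives $\abs{\Ima\det U'}\le\norm{\Ima U'}_1$, where $\norm\cdot_1$ is the trace norm.

The last row of $\Ima U'$ vanishes. The other rows represent $\mathsf{PD}K$, where $K=(e_i(G_k))_{k\le m,\,i\ge2}$. Hence
\[
\Big|\Ima\Big(\bar\zeta\sum_kv_kU_{k1}\Big)\Big|\le\abs\zeta\abs v\,\norm{\mathsf{PD}K}_1\le\abs\zeta\abs v\,\norm{\mathsf{PD}}\abs{\nabla G}.
\]
So the right side of \eqref{eq:LG} is nonnegative.
\end{proof}

Assume now that $L=L_0$ is as in Theorem \ref{mainthm:1}. Then $P_j=P_j'\times\R T$, where $P_1',P_2'\subset\C^m$ are transverse. We orient $P_j$ so that its angle is $\theta_j$. For a function $f\ge0$ on $L$ of polynomial growth with $\cL f\ge0$, inequality \eqref{eq:mono} becomes
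\begin{equation}\label{eq:mean}
f(p)\le(4\pi\tau)^{-n/2}\int_Lf\,e^{-\abs{z-p-\tau T}^2/4\tau}\qquad\text{for all }\tau>0 .
\end{equation}

\begin{lem}\label{lem:decay}
Let $s=(x+\abs z)/2$. There are $C$, $x_0$ and $w_*\in\C^m$ with the following properties.
\begin{enumerate}
\item[(a)] At every $p\in L$ with $x\ge-\abs z/2$, we have $\abs{\theta-\theta_j}+\dist(T_pL,P_j)\le Ce^{-s}$ for some $j$. The distance is that of oriented planes.
\item[(b)] At every $p\in L$ with $x\ge x_0$, we have $\abs{\theta-\theta_j}+\dist(w-w_*,P_j')\le Ce^{-x}$ for some $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $p_i\in L$ with $s(p_i)\to\infty$, and put $R_i^2=\abs x+\abs w^2$ at $p_i$. Then $p_i$ corresponds to the point $R_i^{-1}(w,iy)$ of $L^i_{t_i}$, where $t_i=-x/R_i^2$. Since $y$ is bounded, $\abs x=o(\abs w^2)$ along those $p_i$ with $x<0$. So these spacetime points subconverge to a point $((w_\infty,0),t_\infty)$ with $t_\infty\le0$ and $\abs{w_\infty}^2+\abs{t_\infty}=1$.

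If $t_\infty<0$, Lemma \ref{lem:sheets} applies near this point. If $t_\infty=0$, then $(w_\infty,0)\notin P_1\cap P_2$. By \eqref{eq:neves} and \eqref{eq:mono}, the Gaussian density ratios of $L^i$ near this spacetime point are then at most slightly larger than $1$ at small scales. So White's theorem gives smooth convergence there.

In both cases, as $s\to\infty$ the curvature of $L$ tends to zero, and $(T_pL,\theta)$ approaches $\{(P_1,\theta_1),(P_2,\theta_2)\}$. For large $s_0$, the set $L\cap\{s\ge s_0\}$ accordingly divides into two parts $\Sigma_1$ and $\Sigma_2$.

From $\cL\abs z^2=2n+2x$ we get $\cL s\ge s/\abs z=\abs{Ds}^2$. Hence $\cL e^{-s}\le0$. For $\eps>0$, consider the function
\[
\big(\abs{\theta-\theta_j}-\vartheta e^{s_0-s}-\eps\big)_+^3
\]
on $\Sigma_j$, extended by zero. It is a bounded subsolution on $L$, and $x\le s$ is bounded above on its support. Letting $\tau\to\infty$ in \eqref{eq:mean}, we see that it vanishes. So $\abs{\theta-\theta_j}\le Ce^{-s}$ on $\Sigma_j$. By interior estimates, $\abs\bH+\abs{\nabla^\perp\bH}\le Ce^{-s}$ for $s\ge s_0+1$.

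Let $x\ge-\abs z/2$ at $p$, with $\abs z$ large. Along the ray $p+\sigma T$, the function $s$ increases at rate at least $1/4$. The integral curve of $\nabla x=T-\bH$ starting from $p$ therefore stays within distance $1$ of this ray. Along it, the tangent plane turns with speed at most $C\abs{\nabla^\perp T^\perp}=C\abs{\nabla^\perp\bH}$ and converges to $P_j$. Integrating gives (a).

For large $x_0$, the projection of $\Sigma_j\cap\{x\ge x_0\}$ to the half-space $P_j\cap\{x\ge x_0\}$ is a covering map. By Lemma \ref{lem:sheets} it has one sheet. So this set is a graph, and its gradient is at most $Ce^{-x}$ by (a). It converges to a translate of $P_j$ at the rate $e^{-x}$, uniformly in the remaining variables. The two limiting translates of $P_1'$ and $P_2'$ meet at a point $w_*$, and (b) follows.
\end{proof}

Choose unitary coordinates on $\C^m$ in which $P_2'=\R^m$ and $P_1'=\diag(e^{i\phi_k})\R^m$, with $\phi_k\in(0,\pi)$. Comparing angles shows that $\vartheta+\sum\phi_k=\mu\pi$ for a positive integer $\mu$.

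\begin{lem}\label{lem:angle}
We have $\mu=1$.
\end{lem}
\begin{proof}
Suppose that $\mu\ge2$. We first find unit imaginary quaternions $u_1,\dots,u_m$ such that
\[
\mathfrak q_1=(-1)^\mu\big(e^{u_1\phi_1}\cdots e^{u_m\phi_m}\big)^{-1}
\]
is at distance less than $\vartheta$ from $1$ in $\mathbb S^3$. If $\sum\phi_k<\pi$, then $\vartheta>\pi$ and any choice works.

Otherwise, let $l$ be the first index with $\phi_1+\dots+\phi_l\ge\pi$, and put $\phi=\phi_1+\dots+\phi_{l-1}\in(0,\pi)$. As $u,u'$ vary, $\Rea(e^{u\phi}e^{u'\phi_l})$ takes every value between $\cos(\phi+\phi_l)$ and $\cos(\phi-\phi_l)$. Unit quaternions with the same real part are conjugate, and $\pi\le\phi+\phi_l<2\pi$. So for small $\eps>0$ we can arrange that $e^{u\phi}e^{u'\phi_l}=e^{i(\phi+\phi_l+\eps)}$. Take $u_k=u$ for $k<l$, $u_l=u'$, and $u_k=i$ for $k>l$. Then $\mathfrak q_1=e^{i(\vartheta-\eps)}$, as required.

Hence there are $\kappa\in(0,1)$ and a smooth path $\mathfrak q:[\theta_1,\theta_2]\to\mathbb S^3$ with $\mathfrak q(\theta_1)=\mathfrak q_1$, $\mathfrak q(\theta_2)=1$ and $\abs{\mathfrak q'}\le\kappa$. Define forms on $L$ by
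\[
\Psi=\bigwedge_{k=1}^m\big(\dif\Rea w_k+u_k\dif\Ima w_k\big),\qquad\alpha=(-1)^m\kappa^{-1}e^{\kappa x}\Rea\big(\Psi\,\mathfrak q(\theta)\big).
\]
Then $\dif\alpha=e^{\kappa x}\Rea\big(\Psi\wedge(\mathfrak q\dif x-\kappa^{-1}\mathfrak q'\dif y)\big)$.

We recall Morgan's torus lemma \cite[Chapter 7]{Har}. It says that a real $n$-form on $(\R^2)^n$, which lies in the tensor product of the spaces of one-forms on the factors, attains its comass on a plane spanned by one unit vector from each factor. Since $\mathfrak q'\perp\mathfrak q$ and $\abs{\mathfrak q'}\le\kappa$, the value of $e^{-\kappa x}\dif\alpha$ on such a plane is the real part of a quaternion of norm at most one. Therefore $\dif\alpha\le e^{\kappa x}\dif\mathrm{vol}$ on $L$.

Put $\beta=\kappa^{-1}e^{\kappa x}\iota_{\nabla x}\dif\mathrm{vol}-\alpha$. From $\Delta x=\abs\bH^2=1-\abs{\nabla x}^2$ we obtain
\[
\dif\beta\ge\frac{1-\kappa}\kappa\,e^{\kappa x}\abs\bH^2\dif\mathrm{vol}.
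\]
Let $\epsilon_1,\dots,\epsilon_m$ be the standard basis of $\R^m$. After reversing the orientation of $L$ if necessary, $P_2$ is oriented by $(\epsilon_1,\dots,\epsilon_m,T)$. Then $P_1$ is oriented by $(-1)^\mu(e^{i\phi_1}\epsilon_1,\dots,e^{i\phi_m}\epsilon_m,T)$.

The form $e^{-\kappa x}\beta$ is a smooth function of the oriented tangent plane and of $\theta$. By the choice of $\mathfrak q$, it vanishes at $(P_j,\theta_j)$ for $j=1,2$. Where $x\ge-\abs z/2$, Lemma \ref{lem:decay}(a) gives $\abs\beta\le Ce^{\kappa x-s}\le Ce^{-(1-\kappa)\abs z/4}$. Elsewhere $\abs\beta\le Ce^{-\kappa\abs z/2}$. Since $L$ has Euclidean volume growth, Stokes' theorem yields $\int_Le^{\kappa x}\abs\bH^2=0$. So $\theta$ is constant, a contradiction.
\end{proof}

We can now answer Question \ref{quest}.

\begin{theorem}\label{mainthm:2}
Let $L_t\subset\C^n$ be an ancient solution with bounded angle and $\mathcal E<1+\Theta_n$; for example, with $\mathcal E\le2$. Then either $L_t$ is a static special Lagrangian, or, up to a translation, a unitary transformation and a parabolic dilation,
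\[
L_t=\R^k\times(\Sigma+tT),\qquad0\le k\le n-1 .
\]
Here $\Sigma\subset\C^{n-k}$ is the grim reaper if $k=n-1$, and one of the Joyce--Lee--Tsui translators \eqref{eq:JLT} otherwise.
\end{theorem}
\begin{proof}
If $\theta$ is constant, the flow is static. Otherwise $\mathcal E=2$ by Lemma \ref{lem:basic}. Splitting off a line preserves the hypotheses, so we may assume that the flow does not split. By Theorem \ref{mainthm:1} it is a translator $L+tT$. If $n=1$, then $L$ is a complete non-straight translating curve, that is, a grim reaper.

Let $n\ge2$. By Lemma \ref{lem:angle}, the numbers $\bar\omega_k=\phi_k/2$ satisfy $\vartheta=\pi-2\sum\bar\omega_k$. After a rigid motion of the stated kind and a choice of orientation and grading, we may assume that $w_*=0$, $\theta=-y$, and
\[
P_1'=\diag(e^{i\bar\omega_k})\R^m,\quad P_2'=\diag(e^{-i\bar\omega_k})\R^m,\quad\theta_1=\sum\bar\omega_k,\quad\theta_2=\pi-\sum\bar\omega_k .
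\]
Let $\gamma_k$ be the curves of Example \ref{exam} with these limiting angles, and let $G$ be the function of Lemma \ref{lem:sub}. We claim that $G=0$.

For small $\delta>0$, let $\gamma^\delta_k$ be the curves with limiting angles $\bar\omega_k-\delta$, and let $G^\delta$ be the corresponding function. These curves are defined on $(\theta_1-m\delta,\theta_2+m\delta)$. Their parameters $a^\delta$ converge to $a$, so $G^\delta\to G$ pointwise on $L$. By \eqref{eq:tails}, $\abs{\gamma_k^\delta}^2\le C\abs{\log\delta}$ on $[\theta_1,\theta_2]$, and for $j=1,2$,
\[
\abs{G^\delta}^2\le C\abs{\log\delta}\Big(\dist(w,P_j')+\big(\delta+\abs{\theta-\theta_j}\big)\abs w\Big)^2\quad\text{on }L .
\]
By Lemma \ref{lem:sub} we may apply \eqref{eq:mean} to $\abs{G^\delta}^2$. On $\{x\ge\tau/2\}$ we use Lemma \ref{lem:decay}(b). The rest of $L$ has exponentially small Gaussian measure. For fixed $p$ and large $\tau$ this gives
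\[
\abs{G^\delta(p)}^2\le C\abs{\log\delta}\big(\delta^2\tau+e^{-c\tau}\big).
\]
Taking $\tau=1/\delta$ and letting $\delta\to0$ proves the claim.

Thus $w_k=\xi_k\gamma_k(\theta)$ for smooth real functions $\xi_k$ on $L$. Since $\Ima\zeta=-1$, the Lagrangian condition becomes
\[
\dif\big(x+\tfrac12\abs\xi^2\big)\wedge\dif\theta=0 .
\]
Near a point where $\dif\theta\ne0$, we therefore have $x+\frac12\abs\xi^2=h(\theta)$ for some function $h$, and $(\xi,\theta)$ are local coordinates on $L$. In these coordinates,
\[
\Omega|_L=\Big(\prod_k\gamma_k\Big)\Big(h'-i+\zeta\sum_k\frac{\xi_k^2}{r_k^2}\Big)\dif\xi_1\wedge\dots\wedge\dif\xi_m\wedge\dif\theta .
\]
The coefficient must be a real multiple of $e^{i\theta}$. By \eqref{eq:ode} this forces $h'-i\in\R\zeta$, that is, $h'=\Rea\zeta=(\sigma^2/2)'$.

Translators are real analytic, so $\{\dif\theta\ne0\}$ is dense in $L$. Hence $x+\frac12\abs\xi^2-\frac12\sigma^2$ is constant on $L$. After a translation in $x$, the manifold $L$ is contained in \eqref{eq:JLT}. It is open and closed there, so the two coincide.
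\end{proof}

In dimension two the static solutions are also known. After a hyperk\"ahler rotation, a proper special Lagrangian surface with entropy less than $3$ is an algebraic curve of degree at most two (see \cite{LLS}). Since $\Theta_2=2$, we obtain the following.

\begin{cor}\label{cor}
An ancient solution in $\C^2$ with bounded angle and entropy less than $3$ is a plane, a static special Lagrangian conic, the product of a line with a grim reaper, or a Joyce--Lee--Tsui translator. The conics include the Lagrangian catenoids.
\end{cor}

\begin{thebibliography}{99}

\bibitem{CHH} K. Choi, R. Haslhofer, O. Hershkovits, Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness, Acta Math. 228 (2022).

\bibitem{Tr} Classification of Lagrangian translators with a two-plane blow-down, preprint, arXiv:2612.14309.

\bibitem{CM} T. H. Colding, W. P. Minicozzi II, Complexity of parabolic systems, Publ. Math. IH\'ES 132 (2020).

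\bibitem{DGS} G. De Philippis, C. Gasparetto, F. Schulze, A short proof of Allard's and Brakke's regularity theorems, Int. Math. Res. Not. (2024).

\bibitem{GLMY} D. Gao, Y. Luo, H. Ma, J. Yin, Classification of compact Lagrangian self-similar submanifolds with Legendrian capillary boundary in the unit ball, arXiv:2608.14431.

\bibitem{Har} F. R. Harvey, Spinors and Calibrations, Academic Press, 1990.

\bibitem{Hui} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. 31 (1990).

\bibitem{IJO} Y. Imagi, D. Joyce, J. Oliveira dos Santos, Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\C^m$, Duke Math. J. 165 (2016).

\bibitem{Joy} D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow, EMS Surv. Math. Sci. 2 (2015).

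\bibitem{JLT} D. Joyce, Y.-I. Lee, M.-P. Tsui, Self-similar solutions and translating solitons for Lagrangian mean curvature flow, J. Differential Geom. 84 (2010).

\bibitem{LLS} B. Lambert, J. D. Lotay, F. Schulze, Ancient solutions in Lagrangian mean curvature flow, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021); arXiv:1901.05383.

\bibitem{Law} G. Lawlor, The angle criterion, Invent. Math. 95 (1989).

\bibitem{LWW} M. Li, G. Wang, L. Weng, Lagrangian surfaces with Legendrian boundary, arXiv:1910.05397.

\bibitem{LW} X. Li, Z. Wang, Stationary integral cycles asymptotic to a pair of transverse oriented $n$-planes at infinity, arXiv:2611.14410.

\bibitem{LSS} J. D. Lotay, F. Schulze, G. Sz\'ekelyhidi, Ancient solutions and translators of Lagrangian mean curvature flow, Publ. Math. IH\'ES 140 (2024); arXiv:2204.13836.

\bibitem{LMY} Y. Luo, H. Ma, J. Yin, Uniqueness of embedded minimal Lagrangian tori in $\mathbb{CP}^2$, arXiv:2609.18749.

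\bibitem{LS} Y. Luo, L. Sun, Rigidity theorems for minimal Lagrangian surfaces with Legendrian capillary boundary, arXiv:2007.03279.

\bibitem{Nan} D. Nance, Sufficient conditions for a pair of $n$-planes to be area-minimizing, Math. Ann. 279 (1987).

\bibitem{Nev} A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, Invent. Math. 168 (2007).

\bibitem{PZ} D. Parise, J. J. Zhu, Uniqueness of free boundary minimal annuli, arXiv:2609.17512.

\bibitem{Whi} B. White, A local regularity theorem for mean curvature flow, Ann. of Math. 161 (2005).

\end{thebibliography}

\end{document}
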